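\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\PU}{\mathbf{PU}}
\newcommand{\PGL}{\mathbf{PGL}}
\newcommand{\SL}{\mathbf{SL}}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\tr}{tr}

\title{Representations of small rank and Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth complex projective variety, let $G$ be a simple adjoint group with dual Coxeter number $h^\vee$, and let $\rho:\pi_1(X)\to G$ be Zariski dense. We show that either $\rho$ factors generically through a variety of dimension at most $\max(\rk G,h^\vee-2)$, or $\rho$ is pulled back from a Shimura variety. For $\PGL_2$ this is the theorem of Corlette and Simpson. For $\PGL_{n+1}$, and hence for representations into $\PU(n,1)$, the bound is $n$. The main step is that a non-Hermitian variation of Hodge structure with Zariski dense monodromy depends on at most $h^\vee-2$ parameters. We deduce cases of Simpson's motivicity conjecture in every rank, a form of Siu's rigidity theorem with a linear threshold, and restrictions on faithful representations of complex hyperbolic lattices.
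\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Motivation}

Non-arithmetic lattices in $\PU(n,1)$ are known for $n=2,3$ \cite{DM,DPP,Deraux}, and none is known for $n\ge4$. One way to look for them is to deform a well understood representation until it reaches a lattice. With this aim, Ma \cite{Ma} determined a whole moduli space of representations of a Coxeter group into $\PU(3,1)$.

A torsion-free lattice in $\PU(n,1)$ is the fundamental group of an algebraic variety of dimension $n$, and it comes with a projective representation of rank $n+1$. The deformable hypergeometric representations of Deligne and Mostow also have rank $n+1$ and live on varieties of dimension $n$. By \cite{BU,BFMS}, every lattice in $\PU(n,1)$, $n\geq 2$, is virtually a subgroup of an arithmetic group. So it is natural to ask what can be said about \emph{all} representations of the fundamental group of a variety whose rank is small compared with the dimension. The following is known for Zariski dense representations into $\SL_r(\C)$.
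\begin{itemize}
\item For $r=2$, Corlette and Simpson \cite{CS} proved that the representation projectively comes from a curve or from a Shimura variety.
\item For $r=3$, Langer and Simpson \cite{LS} proved that a rigid integral representation is of geometric origin. Their main step is that a variation of Hodge structure with Hodge numbers $(1,1,1)$ comes from a curve.
\item For every $r$, a representation which is not rigid, or not integral, comes from a variety of dimension at most $r-1$. This is due to Zuo, Katzarkov and Jost--Zuo \cite{Zuo94,Katz,JZ,Zuo}.
\end{itemize}
Simpson \cite{Simpson} proved that rigid representations underlie variations of Hodge structure, and conjectured that they are of geometric origin. To extend the theorem of Corlette and Simpson to higher rank, one has to control the variations whose period domain is not Hermitian symmetric. That is what we do here. We do not construct new lattices, and the existence problem for $n\geq 4$ remains open.

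\subsection{Main results of the paper}

Throughout, $G$ is a connected simple complex algebraic group of adjoint type, with Lie algebra $\g$ and dual Coxeter number $h^\vee$. Put
$$m(G)=\max(\rk G,\ h^\vee-2).$$
The values are listed in Table \ref{table}.

\begin{table}[h]
\centering
\begin{tabular}{|c|c|c|c|c|c|c|c|c|}
\hline
$G$ & $\PGL_r$ & $\mathbf{PSp}_{2g}$ & $\mathbf{PSO}_r,\ r\ge7$ & $G_2$ & $F_4$ & $E_6$ & $E_7$ & $E_8$\\
\hline
$h^\vee-2$ & $r-2$ & $g-1$ & $r-4$ & $2$ & $7$ & $10$ & $16$ & $28$\\
$m(G)$ & $r-1$ & $g$ & $r-4$ & $2$ & $7$ & $10$ & $16$ & $28$\\
\hline
\end{tabular}
\caption{The two bounds.}\label{table}
\end{table}

Let $X$ be a smooth connected complex variety and $\rho:\pi_1(X)\to G$ a Zariski dense representation. We denote by $d(\rho)$ its Shafarevich dimension, see Subsection \ref{subsec:sh}. On a dense Zariski open subset of $X$, the representation $\rho$ is pulled back from a variety of dimension $d(\rho)$. We call $\rho$ \emph{rigid} if its conjugacy class is open in $\operatorname{Hom}(\pi_1(X),G)$, and \emph{integral} if all $\tr\Ad\rho(\gamma)$ are algebraic integers.

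We say that $\rho$ is \emph{of Shimura type} if there are
\begin{itemize}
\item a totally real number field $K\subset\C$ and a $K$-form $\mathbf G$ of $G$, which at each real place of $K$ is compact or of Hermitian type;
\item an arithmetic subgroup $\Lambda<\mathbf G(K)$ which contains $\rho(\pi_1(X))$ and acts holomorphically on the symmetric domain $D$ of $\mathbf G(K\otimes_\Q\R)$;
\item a $\rho$-equivariant holomorphic map $\widetilde X\to D$.
\end{itemize}
Thus $\rho$ is induced by a map from $X$ to the Shimura orbifold $\Lambda\backslash D$. Our main result is the following.

\begin{thm}\label{thm:main}
Let $X$ be a smooth connected complex projective variety and let $\rho:\pi_1(X)\to G$ be Zariski dense.
\begin{enumerate}
\item If $d(\rho)>m(G)$, then $\rho$ is rigid, integral and of Shimura type.
\item If $d(\rho)>h^\vee-2$ and $\rho$ is rigid and integral, then $\rho$ is of Shimura type.
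\end{enumerate}
\end{thm}

For example, a Zariski dense representation of $\pi_1(X)$ into $\PU(3,1)$ comes from a variety of dimension at most three or from a Shimura variety.

The new ingredient is a bound for Griffiths transverse filtrations. The \emph{level} of such a filtration is the largest $k$ with $\g^k\ne0$ in the associated grading of $\g$, see Definition \ref{def:transverse}. A variation of Hodge structure has level zero if it is unitary, and level one if its period domain is a bounded symmetric domain.

\begin{thm}\label{thm:bound}
Let $X$ be a smooth connected quasi-projective variety. Let $\rho:\pi_1(X)\to G$ be Zariski dense and carry a transverse filtration of level at least two. Then
\begin{enumerate}
\item $d(\rho)\le h^\vee-2$;
\item $d(\rho)\le\dim V^{a-1}$ for every non-trivial irreducible $\g$-module $V$, where $V=V^a\oplus V^{a-1}\oplus\cdots$, $V^a\neq 0$, is the induced grading.
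\end{enumerate}
\end{thm}

Equality holds in (1) for the family of quintic threefolds. The classical bounds of Carlson, Kasparian and Toledo \cite{CKT} are local, and quadratic in the Hodge numbers. For integral variations of level at least three, Khelifa \cite{Khelifa} used Hodge loci to get a bound which, for full period domains, is linear in the Hodge numbers. Theorem \ref{thm:bound} includes level two, and it needs no integral structure. So it applies to each Galois conjugate separately, whatever the degree of the trace field. Both points are needed for Theorem \ref{thm:main}.

We give three consequences. The first is a case of Simpson's conjecture.

\begin{cor}\label{cor:abelian}
Let $X$ be smooth, connected and projective. Let $\mathbb V$ be a local system on $X$ whose monodromy $\rho$ is Zariski dense in $\SL_r(\C)$, $r\ge3$. Suppose that $d(\rho)\ge r$, or that $d(\rho)=r-1$ and $H^1(X,\operatorname{End}^0\mathbb V)=0$. Then $\mathbb V$ is a direct summand of $R^1a_*\C$ for an abelian scheme $a:A\to X$.
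\end{cor}

The second should be compared with the rigidity theorems of Siu \cite{Siu} and Carlson--Toledo \cite{CT89}. Those theorems need no density hypothesis, but their thresholds are in general quadratic in the size of the group.

\begin{cor}\label{cor:siu}
Let $G_\R$ be a non-compact real form of $G$, and let $N$ be the quotient of its symmetric space by a torsion-free discrete subgroup of $G_\R^0$. Let $X$ be smooth, connected and projective, and let $f:X\to N$ be continuous with $f_*\pi_1(X)$ Zariski dense. If $f^*$ is non-zero on $H^j(N,\R)$ for some $j>2m(G)$, then $N$ is locally Hermitian symmetric and $f$ is homotopic to a holomorphic or anti-holomorphic map.
\end{cor}

The third concerns complex hyperbolic lattices, arithmetic or not.

\begin{cor}\label{cor:lattice}
Let $\Gamma<\PU(n,1)$ be a torsion-free cocompact lattice. If $m(G)<n$, then every faithful Zariski dense representation $\Gamma\to G$ is rigid and of Shimura type. In particular, for $n\ge4$, the group $\Gamma$ is not isomorphic to a Zariski dense subgroup of $\mathbf{PO}(p,q)$ with $p,q\ge3$ and $p+q\le n+3$.
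\end{cor}

The defining representation of a torsion-free cocompact lattice in $\mathbf{SU}(n,1)$, $n\geq 2$, has $r=n+1$ and $d(\rho)=n$. By Weil's vanishing theorem \cite{Weil} it falls under the second case of Corollary \ref{cor:abelian}. We do not know whether a smaller rank is possible.

\begin{question}
Can a cocompact lattice in $\PU(n,1)$ have a faithful Zariski dense representation into $\PGL_r(\C)$ with $r\le n$?
\end{question}

The proof of Theorem \ref{thm:main} has the following steps.
\begin{itemize}
\item We show that a multivalued map to a flag variety of $G$, which is defined algebraically from $\rho$ and is nowhere a submersion, has rank at least $d(\rho)$. This is a generic form of the Ax--Schanuel theorem \cite{BT,BCFN}. We include a short proof, which follows the differential approach of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}.
\item We apply this to the variety swept out by the lines in a moving Hodge subspace, rather than to the period map. Transversality makes this variety small. Inside the adjoint variety it is tangent to the contact structure, which gives the number $h^\vee-2$. For Calabi--Yau threefolds this tangency is an observation of Bryant and Griffiths \cite{BG}.
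\item We combine Theorem \ref{thm:bound} with the factorization theorem quoted above and with Simpson's theorem, as in \cite{CS}.
\end{itemize}

{\bf Outline.} Section \ref{sec:background} collects the results that we quote. Section \ref{sec:inequality} proves a general inequality for transverse filtrations. Section \ref{sec:pgl} treats $\PGL_r$, the complexification of $\PU(r-1,1)$, which is the model for the general case. Theorem \ref{thm:bound} is proved in Section \ref{sec:general}. Theorem \ref{thm:main} and its corollaries are proved in Section \ref{sec:main}.

\section{Background}\label{sec:background}

All varieties are complex. We fix the split $\Q$-structure on $G$, so that $\operatorname{Aut}(\C)$ acts on representations into $G$. This action preserves kernels, Zariski density, rigidity and integrality.

\subsection{Gradings}\label{subsec:grading}

A \emph{grading of level $k$} is a decomposition
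$$\g=\g^{-k}\oplus\cdots\oplus\g^{k},\qquad \g^k\ne0,$$
where $\g^i$ is the eigenspace of $\operatorname{ad}H$ with eigenvalue $i\in\Z$, for some $H\in\g$. Put $F^p=\bigoplus_{i\ge p}\g^i$, and let $P_0<G$ be the parabolic subgroup with Lie algebra $F^0$. The Killing form $B$ satisfies $B(\g^i,\g^j)=0$ unless $i+j=0$.

Choose a Cartan subalgebra containing $H$, and positive roots for which $H$ is dominant. Let $\vartheta$ be the highest root and let $e_{\pm\vartheta}$ be root vectors. Then $e_{\pm\vartheta}\in\g^{\pm k}$.

If $G$ acts on a variety $M$ and $o\in M$, we write $a\cdot o\in T_oM$ for the tangent vector given by $a\in\g$.

\subsection{The adjoint variety}\label{subsec:adjoint}

The \emph{adjoint variety} is the orbit $M_{\rm ad}\subset\mathbb P(\g)$ of $o=[e_\vartheta]$. It is projective, of dimension $2h^\vee-3$ \cite{Wang}. The $G$-translates of the hyperplane
$$\mathcal D_o=\{a\cdot o:\ B(e_\vartheta,a)=0\}\subset T_oM_{\rm ad}$$
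form a holomorphic contact structure $\mathcal D$ \cite{Boothby}. So a holomorphic map to $M_{\rm ad}$ which is everywhere tangent to $\mathcal D$ has rank at most $h^\vee-2$.

\subsection{Flat bundles and variations of Hodge structure}\label{subsec:vhs}

An \emph{algebraic flat bundle} on $X$ is an algebraic principal $G$-bundle $P\to X$ with an algebraic connection form $\omega$ such that
\begin{equation}\label{eq:MC}
d\omega+\tfrac12[\omega,\omega]=0.
\end{equation}
In a local analytic flat trivialization $P|_U=U\times G$ we have $\omega=g^{-1}dg$.

\begin{defn}\label{def:transverse}
A \emph{transverse filtration of level $k$} on $\rho:\pi_1(X)\to G$ consists of an algebraic flat bundle $(P,\omega)$ with monodromy $\rho$, a grading of level $k$, and an algebraic reduction $P'\subset P$ of the structure group to $P_0$, such that $\omega(TP')\subset F^{-1}$.
\end{defn}

A Zariski dense $\rho$ \emph{underlies a variation of Hodge structure} if its adjoint local system carries a polarized complex variation of Hodge structure whose Hodge decomposition is a grading of each fibre. The Hodge filtration then gives a holomorphic reduction $P'$. Griffiths transversality says that $[a,F^p]\subset F^{p-1}$ for $a\in\omega(TP')$. Applied to $H\in F^0$, this gives $a\in F^{-1}$. These data are algebraic if $X$ is projective, by GAGA, or if they come from an integral variation, by \cite{Schmid}. In both cases we get a transverse filtration.

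The image of such a $\rho$ lies in a real form of $G$, whose maximal compact subgroup has complexified Lie algebra $\bigoplus_i\g^{2i}$. In level zero this real form is compact. In level one it is of Hermitian type, and the period map is a $\rho$-equivariant holomorphic map from $\widetilde X$ to its bounded symmetric domain. Note that a Zariski dense subgroup lies in at most one real form.

\begin{thm}[Simpson {\cite[Lemmas 4.4 and 4.5]{Simpson}}]\label{thm:simpson}
If $X$ is smooth and projective, then a rigid Zariski dense representation of $\pi_1(X)$ into $G$, or into $\SL_r(\C)$, underlies a polarized complex variation of Hodge structure.
\end{thm}

\subsection{The Shafarevich dimension}\label{subsec:sh}

Let $X$ be a smooth connected variety and $\rho$ a representation of $\pi_1(X)$. By Koll\'ar \cite[Theorem 3.6]{Kollar}, there is a dominant rational map with connected fibres
$$\sh_\rho:X\dashrightarrow\operatorname{Sh}_\rho(X)$$
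with the following property. An irreducible subvariety through a very general point of $X$ is contracted by $\sh_\rho$ if and only if $\rho$ has finite image on the fundamental group of its normalization. We put
$$d(\rho)=\dim\operatorname{Sh}_\rho(X).$$

Clearly $d(\rho)\ge1$ if $\rho$ has infinite image, and $d(\rho')\ge d(\rho)$ if $\ker\rho'\subset\ker\rho$. For a dominant morphism of normal varieties, the image of the map on fundamental groups has finite index. So we also have:
\begin{itemize}
\item[$(*)$] Let $Z$ be smooth and connected, and let $u:Z\to X$ be a morphism whose image contains a very general point. If $\rho\circ u_*$ has finite image, then $\sh_\rho\circ u$ is constant.
\end{itemize}

A morphism of varieties is a topological fibre bundle over a dense open subset of its target \cite{Verdier}. Hence the monodromy group of a general fibre of $\sh_\rho$ is normal in the image of $\rho$. If $\rho$ is Zariski dense in $G$, this finite group is trivial. Then, on a dense open subset of $X$, the representation $\rho$ is pulled back by $\sh_\rho$.

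\begin{thm}[Katzarkov \cite{Katz}, Jost--Zuo \cite{JZ}; see \cite{Zuo}]\label{thm:zuo}
Let $X$ be smooth and projective, and let $L$ be a finite extension of $\Q_p$. Let $\rho:\pi_1(X)\to G(L)$ be Zariski dense and unbounded. Then, after a modification and a finite \'etale cover of $X$, the representation $\rho$ factors through a morphism onto a variety of dimension at most $\rk G$. In particular $d(\rho)\le\rk G$.
\end{thm}

\section{An inequality for transverse filtrations}\label{sec:inequality}

\subsection{First integrals of a flat form}

Let $R$ be a smooth connected variety and $\omega$ an algebraic $\g$-valued $1$-form on $R$ satisfying \eqref{eq:MC}. The equation $\delta^{-1}d\delta=\omega$ has a solution $\delta:\widetilde R\to G$, equivariant for a homomorphism $\pi_1(R)\to G$. We call this homomorphism the monodromy of $\omega$.

\begin{lemma}\label{lemma:AS}
Suppose that the monodromy of $\omega$ is Zariski dense, and that $\omega_z:T_zR\to\g$ is not surjective for any $z\in R$. Then there are a dense open subset $R^\circ\subset R$ and a smooth morphism $q:R^\circ\to T$ with connected fibres such that
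\begin{enumerate}
\item $\ker\omega\subset\ker dq$ on $R^\circ$;
\item the monodromy of $\omega$ is trivial on each fibre of $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Passing to a dense open subset does not change the monodromy group. So we may assume that $\omega$ has constant rank. By \eqref{eq:MC}, $\mathcal F=\ker\omega$ is a foliation.

Let $E\subset\C(R)$ be the field of rational functions which are constant along the leaves of $\mathcal F$. It is finitely generated over $\C$. It is also algebraically closed in $\C(R)$, being the field of constants of a set of derivations. So, after shrinking $R$, there is a smooth morphism $q:R\to T$ with $q^*\C(T)=E$ which is a topological fibre bundle with connected fibres. It satisfies (1).

For $z\in R$ put
$$\mathfrak s(z)=\omega_z(\ker dq_z)\subset\g.$$
By (1) these subspaces have constant dimension. So $\mathfrak s$ is a morphism from $R$ to a Grassmannian of $\g$.

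We claim that $\mathfrak s$ is constant along the leaves. Let $u:U\to U'$ be a local analytic submersion whose fibres are connected open pieces of leaves. If $v$ is tangent to $\mathcal F$, then $\iota_v\omega=0$, and $\iota_vd\omega=0$ by \eqref{eq:MC}. Hence $\omega=u^*\omega'$ for a form $\omega'$ on $U'$. Also $q=q'\circ u$ for a map $q'$. Therefore
$$\mathfrak s(z)=\omega'_{u(z)}(\ker dq'_{u(z)}),$$
which proves the claim. The affine coordinates of $\mathfrak s$ thus belong to $E$. After shrinking $T$, the map $\mathfrak s$ is constant on each fibre of $q$.

Let $Z$ be a fibre, and let $\mathfrak s_Z$ be the value of $\mathfrak s$ on $Z$. The form $\omega|_Z$ maps every tangent space of $Z$ onto $\mathfrak s_Z$. So $d\omega|_Z$ also takes values in $\mathfrak s_Z$, and \eqref{eq:MC} shows that $\mathfrak s_Z$ is a Lie subalgebra. Let $S<G$ be the corresponding connected Lie subgroup. Normalize $\delta$ to equal $1$ at a base point in $Z$. Along paths in $Z$ the map $\delta$ stays in $S$. So the monodromy group $\Gamma_Z$ of $Z$ lies in $S$, and in particular it normalizes $\mathfrak s_Z$.

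Since $q$ is a fibre bundle, $\Gamma_Z$ is normal in a Zariski dense subgroup of $G$. So $\Gamma_Z$ is trivial or Zariski dense. In the second case $\mathfrak s_Z$ is a non-zero ideal of $\g$, and hence $\mathfrak s_Z=\g$. This contradicts the hypothesis on $\omega$, and (2) follows.
\end{proof}

\subsection{The map swept out by an orbit of $P_0$}\label{subsec:sweep}

Let $X$ be smooth, connected and quasi-projective. Let $\rho:\pi_1(X)\to G$ be Zariski dense, with a transverse filtration $P'\subset P$. Let $M$ be a projective homogeneous variety of $G$. Fix $o\in M$, with stabilizer $Q$. Put
$$C=P_0\cdot o\subset M,\qquad Y=P'\times_{P_0}C\ \subset\ P\times_GM.$$
The projection $\pi:Y\to X$ is a fibre bundle with smooth connected fibre $C$.

In a flat trivialization over $U\subset X$, the inclusion of $Y$ in $P\times_GM$ becomes a holomorphic map
$$\varphi:\pi^{-1}(U)\to M.$$
Up to the action of $G$ it does not depend on the trivialization, so its rank at a point is well defined. It embeds each fibre of $\pi$ as a translate of $C$. Every $y\in\pi^{-1}(U)$ is represented by a pair $((x,g),o)$ with $(x,g)\in P'$, and then $\varphi(y)=g\cdot o$. Since $g^{-1}dg$ takes values in $F^{-1}$ on $P'$, we get
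\begin{equation}\label{eq:image}
d\varphi(T_yY)\subset g\,(F^{-1}\cdot o).
\end{equation}

\begin{prop}\label{prop:sweep}
Suppose that $F^{-1}\cdot o\ne T_oM$. Then there is a point of $Y$ at which
\begin{equation}\label{eq:rank}
\rk d\varphi\ \ge\ d(\rho)+\dim C.
\end{equation}
In particular,
\begin{equation}\label{eq:basic}
d(\rho)\ \le\ \dim(F^{-1}\cdot o)-\dim(F^0\cdot o).
\end{equation}
\end{prop}

\begin{proof}
Let $R\subset\pi^*P$ consist of the pairs $(y,p)$ such that $y$ is the class of $(p,o)$ in $P\times_GM$. This is an algebraic principal $Q$-bundle over $Y$. Both $Q$ and $C$ are connected, so $R$ is connected and $\pi_1(R)\to\pi_1(X)$ is onto. Let $\omega_R$ be the pull-back of $\omega$ to $R$. It satisfies \eqref{eq:MC}. Its monodromy is the pull-back of $\rho$, which is Zariski dense.

In a flat trivialization,
$$R=\{(y,g):\ g\cdot o=\varphi(y)\},\qquad\omega_R=g^{-1}dg.$$
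So at $z=(y,g)$ we have
$$\operatorname{im}\omega_R=\{a\in\g:\ g(a\cdot o)\in d\varphi(T_yY)\},\qquad
\ker\omega_R=\ker d\varphi_y\times\{0\}.$$
By \eqref{eq:image} and the hypothesis, $d\varphi$ is nowhere surjective. Hence $\omega_R$ is nowhere surjective, and Lemma \ref{lemma:AS} gives a morphism $q:R^\circ\to T$.

Choose $z\in R^\circ$ whose image $x\in X$ is very general. In particular $\sh_\rho$ is defined and submersive at $x$. Let $y\in Y$ be the image of $z$, and let $Z$ be the fibre of $q$ through $z$. The monodromy is trivial on $Z$. By $(*)$, the composition of $Z\to X$ with $\sh_\rho$ is constant. Since $\ker\omega_R\subset T_zZ$ at $z$, we obtain
$$d\pi(\ker d\varphi_y)\subset\ker(d\sh_\rho)_x.$$
Moreover $d\pi$ is injective on $\ker d\varphi_y$, because $\varphi$ embeds the fibres of $\pi$. Therefore
$$\dim\ker d\varphi_y\le\dim X-d(\rho).$$
As $\dim Y=\dim X+\dim C$, this is \eqref{eq:rank}. Now \eqref{eq:basic} follows from \eqref{eq:image} and $\dim C=\dim(F^0\cdot o)$.
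\end{proof}

\section{Transverse filtrations for $\PGL_r$}\label{sec:pgl}

In this section $G=\PGL(V)$ with $\dim V=r$, and we take $M=\mathbb P(V)$. A grading of $\g$ of level $k$ comes from a decomposition
$$V=V^0\oplus\cdots\oplus V^k,\qquad V^0\ne0,\quad V^k\ne0.$$
Put $h^j=\dim V^j$ and $F^pV=\bigoplus_{j\ge p}V^j$. For a variation of Hodge structure the $h^j$ are the Hodge numbers.

\begin{prop}\label{prop:pgl}
If $\rho:\pi_1(X)\to\PGL(V)$ is Zariski dense and carries a transverse filtration of level $k$, then
$$h^j\ge d(\rho)\qquad\text{for }0<j<k.$$
In particular, if $d(\rho)\ge r-1$ then $k\le1$.
\end{prop}

\begin{proof}
We use descending induction on $j$. Since $V^k\ne0$ and $d(\rho)\ge1$, at each step there is a non-zero vector $v\in V^{j+1}$. Take $o=[v]$, so that $T_oM=V/\C v$. Then
$$F^0\cdot o=F^{j+1}V/\C v,\qquad F^{-1}\cdot o\subset F^jV/\C v.$$
As $j>0$, we have $F^jV\ne V$. So \eqref{eq:basic} applies and gives $d(\rho)\le h^j$.

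If $k\ge2$, then $r\ge h^0+h^1+h^k\ge d(\rho)+2$. This proves the last assertion.
\end{proof}

\begin{remark}
For Hodge numbers $(1,1,1)$ we get $d(\rho)=1$. This recovers the factorization through a curve which Langer and Simpson \cite{LS} proved by intersection theory.
\end{remark}

\section{Transverse filtrations for a general simple group}\label{sec:general}

\subsection{Proof of Theorem \ref{thm:bound}}

Let $k\ge2$ be the level.

For (1), take $M=M_{\rm ad}$ and $o=[e_\vartheta]$. The vector $e_\vartheta\in\g^k$ is orthogonal to every $\g^i$ with $i\ne-k$. Since $k\ge2$, we get $B(e_\vartheta,F^{-1})=0$. Therefore
$$F^{-1}\cdot o\subset\mathcal D_o\ne T_oM.$$
So Proposition \ref{prop:sweep} applies. By \eqref{eq:image}, the map $\varphi$ is everywhere tangent to the contact structure. Its rank is therefore at most $h^\vee-2$ at every point. Now \eqref{eq:rank} gives
\begin{equation}\label{eq:contact}
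d(\rho)+\dim\big(P_0\cdot[e_\vartheta]\big)\le h^\vee-2,
\end{equation}
which proves (1).

For (2), let $v\in V^a$ be a highest weight vector, of weight $\lambda$. Take $o=[v]$ and $M=G\cdot o\subset\mathbb P(V)$. Then $T_oM=\g v/\C v$. The weight $\lambda$ is dominant and non-zero, and every simple root occurs in $\vartheta$. So $\langle\lambda,\vartheta^\vee\rangle>0$, and $e_{-\vartheta}v$ is a non-zero vector of $V^{a-k}$. On the other hand
$$F^0v\subset V^a,\qquad F^{-1}v=F^0v\oplus\g^{-1}v\subset V^a\oplus V^{a-1}.$$
Since $k\ge2$, it follows that $F^{-1}\cdot o\ne T_oM$. By \eqref{eq:basic},
$$d(\rho)\le\dim\g^{-1}v\le\dim V^{a-1}.$$
This proves (2). \qed

\subsection{Integral variations}

We restate the bound in terms of period maps.

\begin{cor}\label{cor:period}
Let $\mathbb W$ be a polarized integral variation of Hodge structure on a smooth connected quasi-projective variety. Suppose that its connected algebraic monodromy group $\mathbf H$ is almost simple over $\Q$, and let $h^\vee$ be the dual Coxeter number of a simple factor of $\mathbf H_\C$. If the period map has generic rank greater than $h^\vee-2$, then the Hodge structure on $\operatorname{Lie}\mathbf H$ has only the types $(-1,1)$, $(0,0)$ and $(1,-1)$.
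\end{cor}

\begin{proof}
Pass to a finite cover on which the monodromy lies in $\mathbf H(\Q)$. By the theorem of the fixed part \cite{Schmid}, $\operatorname{Lie}\mathbf H$ is a subvariation of $\operatorname{End}\mathbb W$, and the period map is constant on subvarieties with finite monodromy.

Let $\rho$ be the projection of the monodromy to a simple factor of $\mathbf H^{\rm ad}_\C$. It is Zariski dense and carries a transverse filtration. Since $\mathbf H$ is almost simple over $\Q$, this projection has finite kernel on $\mathbf H(\Q)$. So the period map is constant on the general fibres of $\sh_\rho$, and $d(\rho)>h^\vee-2$. By Theorem \ref{thm:bound} every factor has level at most one.
\end{proof}

\begin{remark}
For smooth quintic threefolds the Hodge numbers are $(1,101,101,1)$ and the period map has rank $101$. The monodromy is Zariski dense in $\mathbf{Sp}_{204}$ \cite{Beauville}, for which $h^\vee-2=101$. So the bound is attained. In level two, the family of Carlson and Toledo \cite{CT17} has Hodge numbers $(2,28,2)$ and $28$ moduli, and $28$ is the value of $h^\vee-2$ for $\mathbf{SO}_{32}$.
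\end{remark}

\section{Representations of large Shafarevich dimension}\label{sec:main}

In this section $X$ is smooth, connected and projective.

\subsection{Some preliminaries}

The next lemma is a known consequence of Theorem \ref{thm:zuo}, see \cite{Zuo}. We recall the argument.

\begin{lemma}\label{lemma:rigid}
If $\rho:\pi_1(X)\to G$ is Zariski dense and $d(\rho)>\rk G$, then $\rho$ is rigid and integral.
\end{lemma}

\begin{proof}
Let $\Sigma$ be an irreducible component of $\operatorname{Hom}(\pi_1(X),G)$ containing $\rho$. It is defined over $\overline\Q$. Let $\rho'\in\Sigma(\C)$ be a generic point over $\overline\Q$. Then $\ker\rho'\subset\ker\rho$, so $\rho'$ has infinite image and $d(\rho')>\rk G$. Also $\Ad\rho'$ is irreducible, as this is an open condition. The Lie algebra of the Zariski closure of the image of $\rho'$ is non-zero and invariant under $\Ad\rho'$. Hence $\rho'$ is Zariski dense.

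The image of $\rho'$ lies in $G(E)$ for a finitely generated field $E$. Suppose that some $t=\tr\Ad\rho'(\gamma)$ is not an algebraic integer. Then there are a prime $p$ and an embedding of $\Q(t)$ in $\overline\Q_p$ with $|t|>1$. Since $\Q_p$ has infinite transcendence degree, this extends to an embedding of $E$ in a finite extension $L$ of $\Q_p$. We obtain an unbounded Zariski dense representation into $G(L)$ with the same kernel as $\rho'$. This contradicts Theorem \ref{thm:zuo}.

So every adjoint trace at the generic point is an algebraic integer. Hence the adjoint traces are constant on $\Sigma$, and $\rho$ is integral. Every $\rho''\in\Sigma$ then has $\Ad\rho''\cong\Ad\rho$. By Zariski density, $\rho''$ differs from $\rho$ by an automorphism of $G$. Thus $\Sigma$ lies in finitely many conjugacy classes of Zariski dense representations. These classes are closed and $\Sigma$ is irreducible, so $\Sigma$ is the class of $\rho$. This holds for every component through $\rho$, so $\rho$ is rigid.
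\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

By Lemma \ref{lemma:rigid} it is enough to prove (2). So let $\rho$ be rigid and integral, with $d(\rho)>h^\vee-2$.

The adjoint traces of $\rho$ generate a number field $K$. By Vinberg's theorem \cite{Vinberg}, the image of $\rho$ lies in $\mathbf G(K)$ for a $K$-form $\mathbf G$ of $G$, and it preserves an $\mathcal O_K$-lattice in the adjoint representation. So it lies in an arithmetic subgroup of $\mathbf G(K)$.

Let $\sigma:K\to\C$ be an embedding, and extend it to an automorphism of $\C$. The representation $\rho^\sigma$ is rigid and Zariski dense. By Theorem \ref{thm:simpson} it underlies a variation of Hodge structure. It has the same kernel as $\rho$, so
$$d(\rho^\sigma)=d(\rho)>h^\vee-2.$$
By Theorem \ref{thm:bound} this variation has level zero or one.

The image of $\rho^\sigma$ lies in a real form of $G$, so its adjoint traces are real. Thus $\sigma(K)\subset\R$ for every $\sigma$, and $K$ is totally real. By Zariski density this real form is $\mathbf G\otimes_{K,\sigma}\R$. In level zero it is compact. In level one it is of Hermitian type, and the period map is a $\rho^\sigma$-equivariant holomorphic map $\widetilde X\to D_\sigma$ to its bounded symmetric domain.

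Let $D$ be the product of the $D_\sigma$ over the embeddings of level one. There is at least one such embedding, since otherwise the arithmetic subgroups of $\mathbf G(K)$ would be finite. The product of the period maps is a $\rho$-equivariant holomorphic map $\widetilde X\to D$. Let $\Lambda$ consist of the elements of the above arithmetic subgroup which act holomorphically on $D$. It has finite index in that subgroup and contains the image of $\rho$. So $\rho$ is of Shimura type. \qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:abelian}]
We first check that $\rho$ is rigid and that its traces are algebraic integers. If $H^1(X,\operatorname{End}^0\mathbb V)=0$, rigidity is clear and integrality is the theorem of Esnault and Groechenig \cite{EG}. If $d(\rho)\ge r$, apply Lemma \ref{lemma:rigid} to the projectivization of $\rho$. As above, $\Ad\rho$ preserves a lattice. So the ratios of the eigenvalues $\lambda_i$ of any $\rho(\gamma)$ are algebraic integers, and so is $\lambda_i^r=\prod_j(\lambda_i/\lambda_j)$.

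Since $\rho$ is irreducible, it is defined over a number field and preserves a lattice over its ring of integers. Restriction of scalars gives a local system $\mathbb W$ of free $\Z$-modules such that $\mathbb W_\C$ is a direct sum of Galois conjugates of $\mathbb V$, including $\mathbb V$ itself. We put a Hodge structure of weight one on $\mathbb W$, following \cite{CS,LS}.

Let $\mathbb U$ be one of these conjugates. By Theorem \ref{thm:simpson} and Proposition \ref{prop:pgl}, it carries a polarized complex variation of Hodge structure with types among $(1,0)$ and $(0,1)$. The polarization gives $\overline{\mathbb U}\cong\mathbb U^*$. This is not isomorphic to $\mathbb U$, because the monodromy is Zariski dense in $\SL_r(\C)$ and $r\ge3$. So complex conjugation pairs off the isotypic components of $\mathbb W_\C$. In each pair, give all the summands of one component the same such structure, and give the other component the conjugate structure. Then $\mathbb W_\R$ is a variation of weight one with a real polarization $\psi_0$.

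By Schur's lemma, a flat pairing between two irreducible summands is zero unless they are conjugate, and then it is a multiple of the polarization. So every flat bilinear form on $\mathbb W_\C$ vanishes on $\mathbb W^{1,0}\times\mathbb W^{1,0}$. The space of flat alternating forms is defined over $\Q$. Choose a rational form $\psi$ in it close to $\psi_0$. It polarizes the Hodge structure at one point of $X$. Since it is non-degenerate and $X$ is connected, it does so at every point.

Thus $\mathbb W$ is a polarizable integral variation with types $(1,0)$ and $(0,1)$. By \cite[4.4.3]{Deligne} it is $R^1a_*\Z$ for an abelian scheme $a:A\to X$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:siu}]
Let $\rho=f_*$. By Corlette's theorem \cite{Corlette}, $f$ is homotopic to a harmonic map $f'$. By the theorem of Siu and Sampson \cite{Siu,Sampson}, $f'$ is pluriharmonic.

Let $Z$ be a resolution of the closure of a very general fibre of $\sh_\rho$. The monodromy on $Z$ is finite, hence trivial. So $f'|_Z$ lifts to a harmonic map from a compact manifold to the symmetric space, and it is constant. Hence $f'$ has real rank at most $2d(\rho)$ on a dense set, and so everywhere. On the other hand some $j$-form has non-zero pull-back under $f'$. Thus $2d(\rho)\ge j>2m(G)$.

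By Lemma \ref{lemma:rigid} and Theorems \ref{thm:simpson} and \ref{thm:bound}, $\rho$ underlies a variation of Hodge structure of level at most one. Its real form is $G_\R$, by Zariski density. This group is not compact, so the level is one and $G_\R$ is of Hermitian type. The period map descends to a map $X\to N$ which is holomorphic for one of the two invariant complex structures. It induces $\rho$, and $N$ is aspherical, so it is homotopic to $f$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lattice}]
The manifold $X=\Gamma\backslash{\bf H}^n_\C$ is projective. The ball contains no compact subvariety of positive dimension. So the fundamental group of the normalization of any positive dimensional closed subvariety of $X$ has infinite image in $\Gamma$. Hence $d(\rho)=n$ for every faithful $\rho$, and the first assertion follows from Theorem \ref{thm:main}.

Now let $p,q\ge3$, $p+q\le n+3$ and $n\ge4$. For $G=\mathbf{PSO}_{p+q}(\C)$ we have $m(G)=3$ if $p+q=6$, and $m(G)=p+q-4$ otherwise. So $m(G)<n$. If $\Gamma$ were a Zariski dense subgroup of $\mathbf{PO}(p,q)$, then the inclusion of a finite index subgroup of $\Gamma$ in $G$ would be of Shimura type. The real form containing it would be compact or of Hermitian type. For $p,q\geq 3$ it is neither.
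\end{proof}

\begin{thebibliography}{99}

\bibitem{BFMS} U. Bader, D. Fisher, N. Miller and M. Stover, \emph{Arithmeticity, superrigidity and totally geodesic submanifolds of complex hyperbolic manifolds}, Invent. Math. 233 (2023).

\bibitem{BT} B. Bakker and J. Tsimerman, \emph{The Ax--Schanuel conjecture for variations of Hodge structures}, Invent. Math. 217 (2019).

\bibitem{BU} G. Baldi and E. Ullmo, \emph{Special subvarieties of non-arithmetic ball quotients and Hodge theory}, Ann. of Math. 197 (2023).

\bibitem{Beauville} A. Beauville, \emph{Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes}, Lecture Notes in Math. 1194, Springer, 1986.

\bibitem{BCFN} D. Bl\'azquez-Sanz, G. Casale, J. Freitag and J. Nagloo, \emph{A differential approach to Ax--Schanuel, I}, arXiv:2102.03384.

\bibitem{Boothby} W. M. Boothby, \emph{Homogeneous complex contact manifolds}, Proc. Sympos. Pure Math. 3, Amer. Math. Soc., 1961.

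\bibitem{BG} R. Bryant and P. Griffiths, \emph{Some observations on the infinitesimal period relations for regular threefolds with trivial canonical bundle}, Arithmetic and Geometry II, Birkh\"auser, 1983.

\bibitem{CKT} J. Carlson, A. Kasparian and D. Toledo, \emph{Variations of Hodge structure of maximal dimension}, Duke Math. J. 58 (1989).

\bibitem{CT89} J. Carlson and D. Toledo, \emph{Harmonic mappings of K\"ahler manifolds to locally symmetric spaces}, Publ. Math. IH\'ES 69 (1989).

\bibitem{CT17} J. Carlson and D. Toledo, \emph{Non-geodesic variations of Hodge structure of maximum dimension}, preprint, 2017.

\bibitem{Corlette} K. Corlette, \emph{Flat $G$-bundles with canonical metrics}, J. Differential Geom. 28 (1988).

\bibitem{CS} K. Corlette and C. Simpson, \emph{On the classification of rank-two representations of quasiprojective fundamental groups}, Compos. Math. 144 (2008).

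\bibitem{Deligne} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).

\bibitem{DM} P. Deligne and G. D. Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES 63 (1986).

\bibitem{Deraux} M. Deraux, \emph{A new non-arithmetic lattice in $\mathrm{PU}(3,1)$}, Algebr. Geom. Topol. 20 (2020).

\bibitem{DPP} M. Deraux, J. R. Parker and J. Paupert, \emph{New non-arithmetic complex hyperbolic lattices}, Invent. Math. 203 (2016).

\bibitem{EG} H. Esnault and M. Groechenig, \emph{Cohomologically rigid local systems and integrality}, Selecta Math. 24 (2018).

\bibitem{JZ} J. Jost and K. Zuo, \emph{Harmonic maps into Bruhat--Tits buildings and factorizations of $p$-adically unbounded representations of $\pi_1$ of algebraic varieties I}, J. Algebraic Geom. 9 (2000).

\bibitem{Katz} L. Katzarkov, \emph{On the Shafarevich maps}, Proc. Sympos. Pure Math. 62, Part 2, Amer. Math. Soc., 1997; see also arXiv:alg-geom/9402012.

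\bibitem{Khelifa} N. Khelifa, \emph{Global variations of Hodge structures of maximal dimension}, arXiv:2412.07053.

\bibitem{Kollar} J. Koll\'ar, \emph{Shafarevich maps and automorphic forms}, Princeton University Press, 1995.

\bibitem{LS} A. Langer and C. Simpson, \emph{Rank $3$ rigid representations of projective fundamental groups}, Compos. Math. 154 (2018).

\bibitem{Ma} J. Ma, \emph{Complexification of an infinite volume Coxeter tetrahedron}, arXiv:2306.15707.

\bibitem{Sampson} J. H. Sampson, \emph{Applications of harmonic maps to K\"ahler geometry}, Contemp. Math. 49 (1986).

\bibitem{Schmid} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).

\bibitem{Simpson} C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992).

\bibitem{Siu} Y.-T. Siu, \emph{Complex-analyticity of harmonic maps, vanishing and Lefschetz theorems}, J. Differential Geom. 17 (1982).

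\bibitem{Verdier} J.-L. Verdier, \emph{Stratifications de Whitney et th\'eor\`eme de Bertini--Sard}, Invent. Math. 36 (1976).

\bibitem{Vinberg} \`E. B. Vinberg, \emph{Rings of definition of dense subgroups of semisimple linear groups}, Math. USSR Izv. 5 (1971).

\bibitem{Wang} W. Wang, \emph{Dimension of a minimal nilpotent orbit}, Proc. Amer. Math. Soc. 127 (1999).

\bibitem{Weil} A. Weil, \emph{On discrete subgroups of Lie groups II}, Ann. of Math. 75 (1962).

\bibitem{Zuo94} K. Zuo, \emph{Factorizations of nonrigid Zariski dense representations of $\pi_1$ of projective algebraic manifolds}, Invent. Math. 118 (1994).

\bibitem{Zuo} K. Zuo, \emph{Representations of fundamental groups of algebraic varieties}, Lecture Notes in Math. 1708, Springer, 1999.

\end{thebibliography}

\end{document}
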